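\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\cov}{\operatorname{cov}}
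\newcommand{\Leb}{\operatorname{Leb}}

\begin{document}

\title{Singular matrices on submanifolds and the exceptional set in Dirichlet's approximation theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A real $m\times n$ matrix is singular if Dirichlet's theorem for it can be improved by every constant factor. Let $\cM$ be a $k$-dimensional $C^1$ submanifold of the space of such matrices, with no normal vector of rank one. We prove that, unless $k=m=n$, the singular matrices on $\cM$ form a set of Hausdorff dimension exactly $k-\frac{mn}{m+n}$. We also prove that on every $C^1$ submanifold of $\R^n$ of dimension $k\geq2$ the singular vectors have dimension at least $k-\frac{n}{n+1}$, with equality for almost every translate of the submanifold. Both results come from a study of divergent trajectories of a diagonal flow on the space of lattices.
\end{abstract}

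\maketitle

\section{Introduction}

\subsection{Diophantine approximation for matrices}
Let $\Phi\in\M(m\times n,\R)$. By Dirichlet's theorem, the system
\begin{equation}\label{eq:dirichlet}
\norm{p}_\infty\leq\mu N^m,\qquad \norm{\Phi p-q}_\infty\leq\mu N^{-n}
\end{equation}
with $\mu=1$ has a solution $p\in\Z^n\setminus\{0\}$, $q\in\Z^m$ for every $N\geq1$. For $0<\mu<1$, the matrix $\Phi$ is called \emph{$DT_\mu$-improvable} if \eqref{eq:dirichlet} is solvable for all large $N$. We write $\mathcal D_\mu$ for the set of these matrices. The elements of
\[
\Sing=\bigcap_{0<\mu<1}\mathcal D_\mu
\]
are the \emph{singular} matrices, introduced by Khintchine \cite{Khi}.

Davenport and Schmidt \cite{DS} showed that $\mathcal D_\mu$ is a null set, and began the study of its intersection with curves. Kleinbock and Weiss \cite{KW} treated nondegenerate submanifolds of $\R^n$ for small $\mu$. Shah \cite{Shah} proved that $\mathcal D_\mu$ is null, for every $\mu<1$, on each analytic curve in $\R^n$ that lies in no affine hyperplane. Shah and L.~Yang \cite{SY} extended this to their supergeneric curves of matrices, and P.~Yang \cite{PY} to analytic curves that lie in no weakly constraining pencil. These theorems say that the exceptional set has measure zero, and it is natural to ask how large it really is.

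For singular matrices in the whole space the answer is known:
\begin{equation}\label{eq:ambient}
\dim_H\Sing=mn-\frac{mn}{m+n}\qquad\text{if }(m,n)\neq(1,1).
\end{equation}
This is due to Cheung \cite{Ch11} for pairs and to Cheung and Chevallier \cite{CC} for vectors. For matrices, the upper bound is due to Kadyrov, Kleinbock, Lindenstrauss and Margulis \cite{KKLM}, and the lower bound to Das, Fishman, Simmons and Urba\'nski \cite{DFSU}, who derived it from their variational principle. On proper submanifolds there are upper bounds, for example in \cite{Kha,SPY}, and existence theorems, which we recall in \S\ref{ss:vectors}. To our knowledge, no general formula for the dimension has been available.

Our aim is to prove such a formula under the following geometric condition.

\begin{definition}\label{def:transversal}
A linear subspace $T\subset\M(m\times n,\R)$ is \emph{transversal} if
\[
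\{Xp:X\in T\}=\R^m\qquad\text{for every }p\in\R^n\setminus\{0\}.
\]
A $C^1$ submanifold $\cM\subset\M(m\times n,\R)$ is \emph{transversal} if all its tangent spaces are.
\end{definition}

\begin{remark}\label{rmk:transversal}
\begin{enumerate}
\item Equivalently, no matrix of rank one is orthogonal to $T$. Thus the condition is open and is preserved by transposition. It forces $\dim T\geq\max(m,n)$.
\item If $k\geq m+n-1$, then almost every $k$-dimensional subspace is transversal; see Appendix~\ref{app}.
\item The condition involves only first derivatives. No assumption is made on the curvature or on the Diophantine type of $\cM$.
\end{enumerate}
\end{remark}

The main result of the paper is the following. Here $\dim_P$ denotes packing dimension.

\begin{theorem}\label{thm:main}
Let $\cM\subset\M(m\times n,\R)$ be a nonempty transversal $C^1$ submanifold of dimension $k$, and exclude the case $k=m=n$. Then
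\[
\dim_H(\Sing\cap\cM)=\dim_P(\Sing\cap\cM)=k-\frac{mn}{m+n}.
\]
Moreover, if $\cM_0$ is a nonempty relatively compact open subset of $\cM$, then
\[
\lim_{\mu\to0}\dim_H(\mathcal D_\mu\cap\cM_0)=k-\frac{mn}{m+n}.
\]
\end{theorem}

The case $k=m=n$ has to be excluded; see \S\ref{sec:obstruction}. The matrices that are singular because $\Phi p=q$ has a nonzero integer solution do not account for the formula, since they lie on countably many submanifolds of $\cM$ of codimension $m$. The case $\cM=\M(m\times n,\R)$ of the theorem is \eqref{eq:ambient}, which we do not use in the proof. Two further cases are as follows.

\begin{corollary}\label{cor:examples}
The singular symmetric $m\times m$ matrices have Hausdorff dimension $m^2/2$ if $m\geq2$. The singular Hankel (or Toeplitz) $m\times n$ matrices have Hausdorff dimension $m+n-1-\frac{mn}{m+n}$ if $(m,n)\neq(1,1)$.
\end{corollary}

\subsection{Divergent trajectories on homogeneous spaces}
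Put $d=m+n$, and identify $\SL(d,\R)/\SL(d,\Z)$ with the space of unimodular lattices in $\R^d$. Let
\[
a(t)=\begin{bmatrix}e^{nt}\I_m&\\&e^{-mt}\I_n\end{bmatrix},\qquad
u(\Phi)=\begin{bmatrix}\I_m&\Phi\\&\I_n\end{bmatrix}.
\]
For $N=e^t>1$ and $\mu<1$, the system \eqref{eq:dirichlet} is solvable exactly when $a(t)u(\Phi)\Z^d$ contains a nonzero vector of supremum norm at most $\mu$. By Mahler's compactness criterion, $\Phi$ is therefore singular if and only if $a(t)u(\Phi)\Z^d$ diverges as $t\to+\infty$. This is Dani's correspondence \cite{Dani}. Also, for any compact set $\mathcal K$ of lattices and all small $\mu$, the trajectory of every $\Phi\in\mathcal D_\mu$ eventually stays outside $\mathcal K$. Hence Theorem~\ref{thm:main} is the case $\Lambda_0=\Z^d$ of the next result.

\begin{theorem}\label{thm:dynamics}
Let $\cM$ be as in Definition~\ref{def:transversal}, of dimension $k$. Let $\cM_0\subset\cM$ be nonempty, open and relatively compact, and let $\Lambda_0$ be any unimodular lattice.
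\begin{enumerate}
\item For every $\epsilon>0$ there is a compact set $\mathcal K$ such that the set of $\Phi\in\cM_0$ with $a(t)u(\Phi)\Lambda_0\notin\mathcal K$ for all large $t$ has packing dimension at most $k-\frac{mn}{d}+\epsilon$.
\item Unless $k=m=n$, the set of $\Phi\in\cM_0$ for which $a(t)u(\Phi)\Lambda_0$ diverges has Hausdorff dimension at least $k-\frac{mn}{d}$.
\end{enumerate}
\end{theorem}

Part (1) follows the method of \cite{KKLM}, which rests on the height functions of Eskin, Margulis and Mozes \cite{EMM}. The new ingredient is Lemma~\ref{lem:basic}. It shows that transversality alone gives the same integrability exponents as the whole space, although $\cM$ may have far fewer than $mn$ dimensions.

The trajectories in part (2) have the shape found in \cite{DFSU}. One lattice vector contracts for a long time and then expands, and a second vector must become short before the first ceases to be. On a submanifold there is not enough freedom to prescribe the rest of the lattice, so the difficulty is to make this exchange possible. We show that it is possible whenever the lattice has a sublattice of small covolume and no sublattice of rank $m$ is comparably small. A second height function, with a modified weight in rank $m$, shows that this property recurs.

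\subsection{Relation to singular vectors on submanifolds}\label{ss:vectors}
When $m=1$ or $n=1$, only open sets are transversal, so Theorem~\ref{thm:main} says nothing about proper submanifolds of $\R^n$. A vector $y\in\R^n$ is \emph{totally irrational} if $1,y_1,\dots,y_n$ are linearly independent over $\Q$. The other vectors are singular for a trivial reason. Extending Khintchine's construction, Kleinbock, Moshchevitin and Weiss \cite{KMW} proved that a connected analytic submanifold of dimension at least two that lies in no rational affine hyperplane contains uncountably many totally irrational singular vectors; see also \cite{HKN}. We obtain the sharp lower bound for the dimension of this set.

\begin{theorem}\label{thm:vectors}
Let $\cM\subset\R^n=\M(1\times n,\R)$ be any nonempty $C^1$ submanifold of dimension $k\geq2$.
\begin{enumerate}
\item We have $\dim_H(\Sing\cap\cM)\geq k-\frac{n}{n+1}$.
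\item If $\cM$ is connected, analytic and contained in no rational affine hyperplane, the same bound holds for the totally irrational singular vectors on $\cM$.
\item For almost every $y\in\R^n$ we have $\dim_H(\Sing\cap(\cM+y))=k-\frac{n}{n+1}$.
\end{enumerate}
\end{theorem}

Part (1) is false for $k=1$; see \S\ref{sec:obstruction}. Its proof is different from that of Theorem~\ref{thm:dynamics}, because a lattice may now contain short vectors on which motion along $\cM$ has no effect.

\subsection{Organization of the paper}
In \S\ref{sec:height} we construct the height functions, assuming a basic lemma on exterior powers. In \S\ref{sec:cycle} we describe one step in the construction of divergent trajectories. The basic lemma is proved in \S\ref{sec:linear}, Theorem~\ref{thm:dynamics} in \S\ref{sec:proof}, and Theorem~\ref{thm:vectors} in \S\ref{sec:vectors}. In \S\ref{sec:obstruction} we give examples in which the conclusions fail. The appendix discusses the transversality condition and proves Corollary~\ref{cor:examples}.

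\begin{notation}
We write $\norm{\cdot}$ for the Euclidean norm on vectors, matrices and exterior powers, and for the operator norm of a derivative. A vector $v\in\R^d$ is written $(v',v'')\in\R^m\oplus\R^n$, so that $u(X)v=(v'+Xv'',v'')$. The symbols $\ll$, $\asymp$ and $O(\cdot)$ have their usual meaning. Implied constants may depend on $m,n,k$ and the chosen chart of $\cM$.
\end{notation}

\section{Non-divergence and height functions}\label{sec:height}

\subsection{Preliminaries on lattices}
Let $\Lambda$ be a unimodular lattice, with successive minima $\lambda_1\leq\dots\leq\lambda_d$. A subspace $V$ is \emph{$\Lambda$-rational} if it is spanned by vectors of $\Lambda$. In that case $\cov V$ denotes the covolume of $V\cap\Lambda$ in $V$, with $\cov\{0\}=1$. By \cite[Lemma 5.6]{EMM},
\begin{equation}\label{eq:submodular}
\cov(V\cap W)\cov(V+W)\leq\cov V\cov W .
\end{equation}
Let $D_r(\Lambda)$ be the maximum of $-\log\cov V$ over all $\Lambda$-rational $V$ of dimension $r$. By Minkowski's second theorem \cite{Cas},
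\begin{equation}\label{eq:minkowski}
D_r(\Lambda)=-\sum_{i\leq r}\log\lambda_i+O(1)=\sum_{i>r}\log\lambda_i+O(1).
\end{equation}
In particular, a trajectory diverges as soon as $\max_rD_r$ tends to infinity along it. Put
\[
g_r=\min\Big(\frac rm,\frac{d-r}{n}\Big),\qquad 0\leq r\leq d.
\]
For $t\geq0$ the largest eigenvalue of $a(t)$ on $\bigwedge^r\R^d$ is $e^{mng_rt}$, so
\begin{equation}\label{eq:speed}
D_r(\Lambda)-mng_rt\leq D_r(a(t)\Lambda)\leq D_r(\Lambda)+O(t).
\end{equation}

\begin{remark}\label{rmk:duality}
Taking the inverse transpose and exchanging the two blocks of coordinates turns $a(t)u(\Phi)$ into the corresponding matrix for $-\Phi^\T\in\M(n\times m,\R)$. Since passage to the dual lattice is a homeomorphism, the roles of $m$ and $n$ in Theorem~\ref{thm:dynamics} may be exchanged.
\end{remark}

\subsection{Cubes and admissible maps}
We begin with a quantitative form of the implicit function theorem. Let $y_c$ be the centre of $[0,1]^k$.

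\begin{lemma}\label{lem:submersion}
Let $\mathcal L$ be a compact set of surjective linear maps $\R^k\to\R^l$. There is $\epsilon_1>0$ with the following property. Let $f:[0,1]^k\to\R^l$ be $C^1$, and suppose that $\norm{Df-\ell}\leq\epsilon_1$ everywhere for some $\ell\in\mathcal L$. Then:
\begin{enumerate}
\item $\Leb\{y:\norm{f(y)}\leq\delta\}\ll\delta^l$ for all $\delta>0$;
\item if $\norm{f(y_c)}\leq\epsilon_1$ and $[0,1]^k$ is cut into $b^k$ equal closed cubes, then $\gg b^{k-l}$ of them contain a zero of $f$.
\end{enumerate}
The implied constants depend only on $\mathcal L$.
\end{lemma}

\begin{proof}
Split the coordinates as $y=(y_1,y_2)\in\R^l\times\R^{k-l}$ so that the restriction $\ell_1$ of $\ell$ to the first factor satisfies $\norm{\ell_1^{-1}}\leq C$. By compactness $C$ can be taken to depend only on $\mathcal L$. If $\epsilon_1\leq1/(2C)$, then for fixed $y_2$ the map $y_1\mapsto y_1-\ell_1^{-1}f(y_1,y_2)$ is $\frac12$-Lipschitz. So the set in (1) meets each fibre in a set of diameter at most $4C\delta$, which proves (1).

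In (2), if $\epsilon_1$ is small and $y_2$ lies in a small fixed ball about the central value, this map sends the closed ball of radius $\frac12$ about the centre of $[0,1]^l$ into itself. Its fixed point gives a zero of $f$. Thus the projection of the zero set to $\R^{k-l}$ contains a ball of radius $\gg1$.
\end{proof}

Until the end of \S\ref{sec:proof} we work near one point of $\cM$. Let $\varphi$ be a $C^1$ parametrization with $\varphi(0)$ equal to this point, and put $L=D\varphi(0)$. By transversality, the maps $y\mapsto(Ly)p$ with $\norm p=1$ form a compact set of surjections, and so do the maps $y\mapsto-(Ly)^\T\xi$ with $\norm\xi=1$. Fix $\epsilon_1$ for which Lemma~\ref{lem:submersion} holds for both sets, and which is less than half the least singular value of $L$.

\begin{definition}
A $C^1$ map $Y:[0,1]^k\to\M(m\times n,\R)$ is \emph{admissible} if $Y(0)=0$ and $\norm{DY-L}\leq\epsilon_1$ everywhere.
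\end{definition}

Admissible maps are uniformly bounded and uniformly bi-Lipschitz. Fix a closed cube $Q_0$ centred at $0$ on which $\norm{D\varphi-L}\leq\epsilon_1$, and write $\Lambda(x,t)=a(t)u(\varphi(x))\Lambda_0$. For a cube $Q=x_Q+e^{-dt}[0,1]^k\subset Q_0$ put
\[
t(Q)=t,\qquad\Lambda_Q=\Lambda(x_Q,t),\qquad
Y_Q(y)=e^{dt}\big(\varphi(x_Q+e^{-dt}y)-\varphi(x_Q)\big).
\]
Then $Y_Q$ is admissible. Since $a(t)u(X)a(-t)=u(e^{dt}X)$, we have
\begin{equation}\label{eq:cocycle}
\Lambda(x,t(Q)+s)=a(s)u(Y_Q(y))\Lambda_Q\qquad\text{for }x=x_Q+e^{-dt(Q)}y\in Q.
\end{equation}
In particular, for $x\in Q$ the lattices $\Lambda(x,t(Q))$ and $\Lambda_Q$ differ by a bounded element of $\SL(d,\R)$.

A \emph{step} is a number $\tau>0$ such that $e^{d\tau}$ is an integer. Given a step, the \emph{children} of $Q$ are the $e^{dk\tau}$ equal closed cubes into which $Q$ is cut. The descendants of $Q_0$ are called \emph{grid cubes}.

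\subsection{Height functions}
The height functions rest on the following estimate, whose proof we postpone to \S\ref{sec:linear}.

\begin{lemma}[Basic Lemma]\label{lem:basic}
Let $0<r<d$ and $0<\beta<1/g_r$. For every admissible $Y$, every nonzero decomposable $w\in\bigwedge^r\R^d$ and every $t\geq0$,
\[
\int_{[0,1]^k}\norm{a(t)u(Y(y))w}^{-\beta}\dd y\ll_\beta e^{-\beta mng_rt}\norm w^{-\beta}.
\]
\end{lemma}

A \emph{profile} is a concave sequence $(h_r)_{0\leq r\leq d}$ with $h_0=h_d=0$ and $0<h_r\leq g_r$ for $0<r<d$. The sequence $(g_r)$ is itself a profile. The next proposition adapts the construction of \cite{EMM,KKLM} to a general profile.

\begin{proposition}\label{prop:height}
Let $(h_r)$ be a profile and let $0<\theta<\min_{0<r<d}h_r/g_r$. There is $C_0\geq1$ such that, for every step $\tau$, there are a function $\Psi\geq0$ on the space of lattices and a constant $B=B(\tau)$ with the following properties.
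\begin{enumerate}
\item $\abs{\Psi(\Lambda)-\max_{0<r<d}D_r(\Lambda)/h_r}\leq B$ for every $\Lambda$.
\item If $\Psi(\Lambda_Q)<B$, then $\Psi(\Lambda_{Q'})\leq2B$ for every child $Q'$ of $Q$.
\item If $\Psi(\Lambda_Q)\geq B$, then the average of $e^{\theta\Psi(\Lambda_{Q'})}$ over the children $Q'$ of $Q$ is at most $C_0e^{-\theta mn\tau}e^{\theta\Psi(\Lambda_Q)}$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof assuming Lemma~\ref{lem:basic}]
Choose $\omega=\omega(\tau)>0$ such that, for all admissible $Y$ and all $0<r<d$, the matrices $a(\tau)u(Y(y))$ change norms in $\bigwedge^r\R^d$ by a factor between $e^{-\omega h_r}$ and $e^{\omega h_r}$. For a $\Lambda$-rational $V$ of dimension $0<r<d$ put
\[
\psi(V)=\frac{-\log\cov V-3\omega r(d-r)}{h_r},
\]
and let $\Psi(\Lambda)=\max(0,\max_V\psi(V))$. Under $a(\tau)u(Y(y))$ each $\psi(V)$ changes by at most $\omega$, and hence so does $\Psi$. Since $D_1\geq-O(1)$, properties (1) and (2) hold for a suitable $B>\omega$.

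Write $\Psi=\Psi(\Lambda)$, and call $V$ \emph{relevant} if $\psi(V)\geq\Psi-2\omega$. We claim that there is at most one relevant subspace of each dimension. Suppose that $V\neq W$ are relevant of dimension $r$, and let $\dim(V\cap W)=r-j$, so that $j\geq1$. Every rational subspace of dimension $i\in[0,d]$ has $-\log\cov\leq h_i\Psi+3\omega i(d-i)$. By \eqref{eq:submodular},
\[
2h_r(\Psi-2\omega)+6\omega r(d-r)\leq(h_{r-j}+h_{r+j})\Psi+6\omega r(d-r)-6\omega j^2 .
\]
As the profile is concave and $\Psi\geq0$, this gives $6\omega\leq4\omega h_r\leq4\omega$, which is absurd.

Now let $\Lambda=\Lambda_Q$, $Y=Y_Q$ and $\Psi\geq B$. The value of $\Psi$ at $a(\tau)u(Y(y))\Lambda$ is at least $\Psi-\omega>0$, so it is attained at the image of a relevant subspace. If $w_V$ is a unit vector in the top exterior power of $V$, it follows that
\[
e^{\theta\Psi(a(\tau)u(Y(y))\Lambda)}\leq e^{\theta\Psi}\sum_{V\text{ relevant}}\norm{a(\tau)u(Y(y))w_V}^{-\theta/h_{\dim V}} .
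\]
The sum has fewer than $d$ terms. By Lemma~\ref{lem:basic} with $\beta=\theta/h_r$, each has integral $\ll e^{-\theta mn\tau g_r/h_r}\leq e^{-\theta mn\tau}$. Finally, for $x$ in a child $Q'$ we have $\Psi(\Lambda(x,t(Q')))=\Psi(\Lambda_{Q'})+O(1)$, with a constant independent of $\tau$. Together with \eqref{eq:cocycle} this proves (3).
\end{proof}

\section{Construction of divergent trajectories}\label{sec:cycle}

In this section we assume that $m\geq n$ and exclude $k=m=n$. Then $m\geq2$, and $k>m$ if $m=n$.

Fix $c<1$ so close to $1$ that $c\geq1-\frac1{2m}$ and
\begin{equation}\label{eq:c}
2c-1>\frac{n^2}{m^2}\quad\text{if }m>n,\qquad\quad
4(1-c)\,m\left(\tbinom{2m}{m}+k\right)\leq1\quad\text{if }m=n.
\end{equation}
Put $h_m=c$ and $h_r=g_r$ for $r\neq m$. This is a profile, because $g_{m-1}+g_{m+1}=2-\frac1m-\frac1n\leq2c$. We use Proposition~\ref{prop:height} with this profile and $\theta=c/2$. Put $\eta=(1-c)/2$, so that $(1+\eta)c\leq1-\eta$, and define
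\[
P(\Lambda)=\max_{0<r<d,\ r\neq m}\frac{D_r(\Lambda)}{g_r}.
\]
Since $m\geq2$, we have $P\geq mD_1$. By \eqref{eq:speed} and \eqref{eq:cocycle}, there is a constant $C_1$ such that
\begin{equation}\label{eq:life}
P(\Lambda(x,t(Q)+s))\geq P(\Lambda_Q)-mns-C_1\qquad(x\in Q,\ s\geq0).
\end{equation}
We say that $Q$ is \emph{$A$-bounded} if $D_r(\Lambda_Q)\leq(1+\eta)Ah_r$ for all $0<r<d$.

\begin{proposition}\label{prop:cycle}
For every sufficiently large $S$ there are a step $\tau$ and a number $A_0$ with the following property. Let $A\geq A_0$, and let $Q$ be an $A$-bounded grid cube. Then there is a finite family of grid cubes $Q''\subset Q$ with disjoint interiors, with positive weights $\rho(Q'')$ of sum $1$, such that each $Q''$ satisfies the following, where $T=t(Q'')-t(Q)$.
\begin{enumerate}
\item $SA\leq T\ll SA$ and $\rho(Q'')\leq\exp\big(-dT\,(k-\frac{mn}{d}-O(1/S))\big)$.
\item $Q''$ is $(A+1)$-bounded and $P(\Lambda_{Q''})\geq A+1$.
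\item If $P(\Lambda_Q)\geq A$, then $P(\Lambda(x,t))\geq\eta A/2-O(1)$ for all $x\in Q''$ and $t(Q)\leq t\leq t(Q'')$.
\end{enumerate}
The implied constants do not depend on $S$, $\tau$ or $A$.
\end{proposition}

\begin{proof}
The parameters are chosen in the order $S$, $\tau$, $A_0$, and we take $A_0\geq\max(\tau,1)$. Write $Y=Y_Q$. Let $\sigma$ be the least multiple of $\tau$ with $\sigma\geq SA$.

\emph{Step 1: the choice of a vector.} Let $\lambda$ be the $(m+1)$-st minimum of the lattice $u(Y(y_c))\Lambda_Q$. By \eqref{eq:minkowski},
\[
n\log\lambda\leq D_m(\Lambda_Q)+O(1)\leq(1-\eta)A+O(1).
\]
This lattice has $m+1$ independent vectors of norm at most $\lambda$, and their span meets $0\oplus\R^n$ nontrivially. Take a vector of norm $C\lambda$ in the intersection, where $C$ is a large constant, and round its coefficients to integers. We obtain $v\in\Lambda_Q$ with
\[
\norm{v'+Y(y_c)v''}\leq d\lambda,\qquad(C-d)\lambda\leq\norm{v''}\leq(C+d)\lambda .
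\]
If $C$ is large enough, Lemma~\ref{lem:submersion}(2) applies to $f(y)=(v'+Y(y)v'')/\norm{v''}$. Let $\mathcal F$ be the family of descendants $Q'$ of $Q$ with $t(Q')=t(Q)+\sigma$ that contain a zero of $f$, in the coordinate $y$ of \eqref{eq:cocycle}. Then
\begin{equation}\label{eq:slices}
\#\mathcal F\gg e^{d(k-m)\sigma}.
\end{equation}

\emph{Step 2: contraction.} On a cube $Q'\in\mathcal F$ we have $\norm{f}\ll e^{-d\sigma}$, and hence $\norm{a(s)u(Y(y))v}\ll e^{-ms}\lambda$ for $0\leq s\leq\sigma$. Therefore
\begin{equation}\label{eq:new}
P(\Lambda(x,t(Q)+s))\geq m^2s-\frac mn(1-\eta)A-O(1)\qquad(x\in Q',\ 0\leq s\leq\sigma).
\end{equation}
If $P(\Lambda_Q)\geq A$, then by \eqref{eq:life} the left side is also at least $A-mns-C_1$. Add $m/d$ times this bound to $n/d$ times \eqref{eq:new}. The terms in $s$ cancel, and we obtain the lower bound $\frac md\eta A-O(1)$. As $m/d\geq\frac12$, this proves (3) up to time $t(Q)+\sigma$. By \eqref{eq:new} and \eqref{eq:speed} we also have
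\begin{equation}\label{eq:P1}
m^2\sigma-O(A)\leq P(\Lambda_{Q'})\ll\sigma .
\end{equation}

\begin{claim}\label{claim}
At least half of the cubes $Q'\in\mathcal F$ satisfy $D_m(\Lambda_{Q'})\leq(2c-1)m^2\sigma$.
\end{claim}

If $m>n$, the least eigenvalue of $a(\sigma)$ on $\bigwedge^m\R^d$ is $e^{-n^2\sigma}$. So $D_m(\Lambda_{Q'})\leq n^2\sigma+O(A)$ for every $Q'$, and the claim follows from \eqref{eq:c} when $S$ is large.

Let $m=n$, and put $E=e^{2(1-c)m^2\sigma}$ and $N=\binom{2m}{m}$. By \eqref{eq:c}, $E^{N+k}\leq e^{m\sigma/2}$. Suppose that $Q'$ violates the claim, and let $y$ correspond to its corner $x_{Q'}$. Then there is a nonzero decomposable $w\in\bigwedge^m\Lambda_Q$ with
\[
\norm{a(\sigma)u(Y(y))w}<Ee^{-m^2\sigma}.
\]
Let $w_0$ be a unit vector in $\bigwedge^m(0\oplus\R^m)$. The eigenvalue of $a(\sigma)$ on $w_0$ is $e^{-m^2\sigma}$, and all its other eigenvalues are at least $e^{-m^2\sigma+2m\sigma}$. Hence $\norm w\ll E$ and
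\begin{equation}\label{eq:near}
u(Y(y))w=\alpha w_0+O(Ee^{-2m\sigma}).
\end{equation}
Since $\norm w\geq e^{-A}$, we have $\abs\alpha\gg e^{-A}$ when $S$ is large.

Suppose that \eqref{eq:near} holds, with the same $w$, at another point $\tilde y$. Apply $u(X)$ to \eqref{eq:near}, where $X=Y(\tilde y)-Y(y)$. The distance from $u(X)w_0$ to $\R w_0$ is at least $\norm X$, so $\norm X\ll Ee^{A-2m\sigma}$. As $Y$ is bi-Lipschitz, each $w$ accounts for $\ll(Ee^A)^k$ cubes $Q'$. All the minima of $\Lambda_Q$ are $e^{O(A)}$, so there are at most $(Ee^{O(A)})^N$ possible $w$. The number of cubes that violate the claim is thus at most $e^{m\sigma/2+O(A)}\leq e^{m\sigma}$. On the other hand $\#\mathcal F\gg e^{2m\sigma}$ by \eqref{eq:slices}, since $k>m$. This proves the claim.

\emph{Step 3: expansion.} Keep only the cubes $Q'$ given by Claim~\ref{claim}. Fix one of them and write $P_1=P(\Lambda_{Q'})$. For large $S$, the claim and \eqref{eq:P1} give $D_m(\Lambda_{Q'})\leq cP_1$. Hence $\Psi(\Lambda_{Q'})\leq P_1+B$ by Proposition~\ref{prop:height}(1). Let $\sigma'$ be the largest multiple of $\tau$ such that
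\[
P_1-mn\sigma'-C_1\geq A+1.
\]
By \eqref{eq:P1},
\begin{equation}\label{eq:sigma}
\frac mn\sigma-O(A)\leq\sigma'\ll\sigma .
\end{equation}
By \eqref{eq:life}, $P(\Lambda(x,t))\geq A+1$ for all $x\in Q'$ and $t(Q')\leq t\leq t(Q')+\sigma'$. This gives the rest of (3), and the second assertion of (2), for every descendant $Q''$ of $Q'$ with $t(Q'')=t(Q')+\sigma'$.

Take $\tau$ so large that $C_0e^{-\theta mn\tau}\leq\frac12$. Iterating Proposition~\ref{prop:height}(2) and (3), we find that the average of $e^{\theta\Psi(\Lambda_{Q''})}$ over these descendants is at most
\[
C_0^{\sigma'/\tau}e^{\theta(P_1+B-mn\sigma')}+2e^{2\theta B}.
\]
By Markov's inequality and the maximality of $\sigma'$, at least half of them satisfy
\[
\Psi(\Lambda_{Q''})\leq A+O(SA/\tau)+O_\tau(1).
\]
Choose $\tau$ so that the second term is at most $\eta A/2$. Then choose $A_0$ so that $\Psi(\Lambda_{Q''})+B\leq(1+\eta)A$ for $A\geq A_0$. By Proposition~\ref{prop:height}(1) these cubes $Q''$ are $A$-bounded, and they form our family.

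Give equal weights to the cubes $Q'$ that were kept, and divide the weight of each equally among its selected descendants. With $T=\sigma+\sigma'$, we have
\[
\rho(Q'')\ll e^{-d(k-m)\sigma-dk\sigma'}=e^{-dT(k-m\sigma/T)} .
\]
By \eqref{eq:sigma}, $m\sigma/T\leq mn/d+O(1/S)$. The implied constant in the bound for $\rho(Q'')$ is at most $e^{dT/S}$ if $A_0$ is large. This proves (1).
\end{proof}

\section{A linear dynamical result}\label{sec:linear}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
Suppose first that $r\leq m$, so that $g_r=r/m$. We may assume that $\norm w=1$. Let $V\subset\R^d$ be the subspace represented by $w$, and define
\[
M_y:V\to\R^m,\qquad M_yv=v'+Y(y)v''.
\]
Let $s_1(y)\leq\dots\leq s_r(y)$ be the singular values of $M_y$. They are uniformly bounded. Put $J(y)=s_1(y)\cdots s_r(y)$. The component of $u(Y(y))w$ in $\bigwedge^r(\R^m\oplus0)$ has norm $J(y)$, and $a(t)$ multiplies this component by $e^{nrt}=e^{mng_rt}$. So it is enough to show that
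\begin{equation}\label{eq:J}
\int_{[0,1]^k}J(y)^{-\beta}\dd y\ll_\beta1\qquad(0<\beta<m/r).
\end{equation}

Let $0<\delta\leq\delta_0$, where $\delta_0$ is a small constant. We estimate in two ways the measure of
\[
\mathcal E=\{(y,v)\in[0,1]^k\times V:\ \tfrac12\leq\norm v\leq d,\ \norm{M_yv}\leq d\delta\}.
\]
If $(y,v)\in\mathcal E$, then $\norm{v''}\gg1$, because $Y$ is bounded and $\delta_0$ is small. For each fixed $v$ we can therefore apply Lemma~\ref{lem:submersion}(1) to $y\mapsto M_yv/\norm{v''}$. This gives
\begin{equation}\label{eq:E}
\Leb(\mathcal E)\ll\delta^m.
\end{equation}
Now fix $y$ with $s_1(y)\leq\delta$, and use coordinates $z_1,\dots,z_r$ on $V$ in an orthonormal basis of singular vectors of $M_y$. The fibre of $\mathcal E$ over $y$ contains the box
\[
\tfrac12\leq z_1\leq1,\qquad\abs{z_i}\leq\min(1,\delta/s_i(y))\quad(2\leq i\leq r).
\]
The volume of this box is always $\gg\delta^{r-1}$. Thus $\Leb\{s_1\leq\delta\}\ll\delta^{m-r+1}$ by \eqref{eq:E}, and so $J>0$ almost everywhere. If $y$ lies in $S_\delta=\{\delta/2<s_1\leq\delta\}$, the volume of the box is $\gg\delta^r/J(y)$. Hence
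\[
\int_{S_\delta}J(y)^{-1}\dd y\ll\delta^{m-r}.
\]
On $S_\delta$ we have $\delta^r\ll J\ll\delta$. Consequently
\[
\int_{S_\delta}J(y)^{-\beta}\dd y\ll_\beta
\begin{cases}\delta^{m-r\beta}&\text{if }\beta\geq1,\\ \delta^{m-r+1-\beta}&\text{if }\beta<1.\end{cases}
\]
Both exponents are positive. We sum over $\delta=2^{-j}\delta_0$ and note that $J\geq\delta_0^r$ where $s_1>\delta_0$. This proves \eqref{eq:J}.

If $r>m$, we use the Hodge star $\bigwedge^r\R^d\to\bigwedge^{d-r}\R^d$. It is an isometry, it preserves decomposability, and it turns the action of an element of $\SL(d,\R)$ into that of its inverse transpose. By Remark~\ref{rmk:duality} we are reduced to the case just treated, with $(n,m,d-r,-Y^\T)$ in place of $(m,n,r,Y)$. Our choice of $\epsilon_1$ allows this. The resulting range is $\beta<n/(d-r)=1/g_r$, and the resulting rate is $m(d-r)=mng_r$.
\end{proof}

\section{Proof of the dimension formula}\label{sec:proof}

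\begin{proof}[Proof of Theorem~\ref{thm:dynamics}(1)]
The closure of $\cM_0$ is covered by finitely many sets of the form $\varphi(Q_0)$, so it is enough to treat one of them. Apply Proposition~\ref{prop:height} with $h_r=g_r$ and $\theta<1$. Let $\mathcal K=\{\Lambda:D_1(\Lambda)\leq B'\}$, which is compact. Take $B'$ so large that $\Psi(\Lambda_Q)\geq B$ whenever $\Lambda(x,t(Q))\notin\mathcal K$ for some $x\in Q$.

Fix $j_0$. For $j\geq j_0$, let $\mathcal Q_j$ be the set of grid cubes of generation $j$ such that $\Psi\geq B$ at the cube and at all its ancestors of generation at least $j_0$. By Proposition~\ref{prop:height}(3),
\[
\#\mathcal Q_j\leq\sum_{Q\in\mathcal Q_j}e^{\theta\Psi(\Lambda_Q)}\ll_{j_0,\tau,\Lambda_0}\big(C_0e^{dk\tau-\theta mn\tau}\big)^j .
\]
These cubes have side $\asymp e^{-dj\tau}$. So the set of points that are covered by $\mathcal Q_j$ for every $j\geq j_0$ has upper box dimension at most
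\[
k-\theta\,\frac{mn}{d}+\frac{\log C_0}{d\tau}.
\]
Every $x\in Q_0$ whose trajectory eventually avoids $\mathcal K$ lies in this set for some $j_0$. It remains to take $\theta$ close to $1$ and then $\tau$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dynamics}(2)]
By Remark~\ref{rmk:duality} we may assume that $m\geq n$. Choose the chart so that $\varphi(Q_0)\subset\cM_0$. Fix a large $S$, and take $\tau$ and $A_0$ from Proposition~\ref{prop:cycle}. After increasing $A_0$, we may assume that $Q_0$ is $A_0$-bounded.

Call $Q_0$ the cube of stage $0$. Applying Proposition~\ref{prop:cycle} with $A=A_0+i$ to each cube of stage $i$ gives the cubes of stage $i+1$. Let $\mathcal C$ be the set of points that lie in a nested sequence of cubes of all stages. Every cube $Q$ of stage $i\geq1$ has $P(\Lambda_Q)\geq A_0+i$. So by part (3) of the proposition, $P(\Lambda(x,t))\to\infty$ for every $x\in\mathcal C$. These trajectories diverge.

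The weights define a probability measure $\nu$ on the set of infinite descending chains of grid cubes. For a grid cube $R$, let $\nu(R)$ be the mass of the chains that pass through $R$. By part (1) of the proposition, every cube $Q$ of stage $i$ satisfies
\[
\nu(Q)\ll e^{-dt(Q)s},\qquad s=k-\frac{mn}{d}-O(1/S)>0,
\]
and $t(Q)-t(Q_0)\geq i^2/2$.

Let $R$ be any grid cube with $\nu(R)>0$, and let $Q$ be the cube of largest stage $i$ that contains it. Then $R$ contains a cube of stage $i+1$. So
\[
t(R)-t(Q)\ll S(A_0+i)=o(t(Q))\qquad\text{as }t(R)\to\infty.
\]
Hence $\nu(R)\leq\nu(Q)\ll e^{-dt(R)(s-o(1))}$. A ball whose radius is the side of $R$ meets $O(1)$ grid cubes of that size. The mass distribution principle \cite[Ch.~4]{Fal}, applied to the image of $\nu$ on $\mathcal C$, gives $\dim_H\mathcal C\geq s$. We conclude by letting $S\to\infty$.
\end{proof}

\section{Singular vectors on submanifolds}\label{sec:vectors}

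In this section $m=1$ and $d=n+1\geq3$. The main step is to prove Theorem~\ref{thm:vectors}(1) for $k=2$, where the required bound is $1+1/d$. As in \cite{Khi,KMW}, we pass from one rational hyperplane to the next. The point is to have many choices at each passage, whatever the shape of the lattice may be.

\subsection{A family of norms}
Parametrize a piece of the surface by a $C^1$ map $\varphi$ on an open disc $\Omega\subset\R^2$ centred at $0$. We can arrange that $\norm{\partial_i\varphi-e_i}\leq1/100$ on $\Omega$, where $e_1,e_2\in\R^n$ are orthonormal. For $v\in\R\oplus\R^n$, $x\in\Omega$ and $\delta>0$ put
\[
F_v(x)=v'+\varphi(x)\cdot v'',\qquad N_{x,\delta}(v)=\max\big(\abs{F_v(x)}/\delta,\ \norm{v''}\big).
\]
Let $\lambda_i(x,\delta)$ be the successive minima of $\Z^d$ for the norm $N_{x,\delta}$. They do not decrease when $\delta$ decreases. Since $\norm{\nabla F_v}\leq2\norm{v''}$, we have
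\begin{equation}\label{eq:stable}
N_{\tilde x,\delta}\leq(1+2C)N_{x,\delta}\qquad\text{if }\norm{x-\tilde x}\leq C\delta .
\end{equation}
By Minkowski's theorem $\prod_i\lambda_i(x,\delta)\asymp\delta^{-1}$. In particular,
\begin{equation}\label{eq:ends}
\lambda_d(x,\delta)\gg\delta^{-1/d},\qquad
\delta^{1/d}\lambda_1(x,\delta)\ll\big(\delta^{1/d}\lambda_d(x,\delta)\big)^{-1/n}.
\end{equation}
If $\delta=e^{-dt}$, then $a(t)u(\varphi(x))v=\delta^{1/d}(F_v(x)/\delta,v'')$. Thus $\varphi(x)$ is singular if and only if $\delta^{1/d}\lambda_1(x,\delta)\to0$ as $\delta\to0$.

Call $v$ \emph{aligned} if $v''\neq0$ and $v''/\norm{v''}$ is within $1/50$ of $e_1$. Then $\partial_1F_v\geq0.97\norm{v''}$ and $\abs{\partial_2F_v}\leq0.03\norm{v''}$. So if $F_v(z)=0$ and $B(z,\delta)\subset\Omega$, the zero set of $F_v$ contains the graph of a function $x_1=\gamma(x_2)$ on $\abs{x_2-z_2}\leq\delta/2$, with $\gamma(z_2)=z_1$ and $\abs{\gamma'}\leq1/30$.

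\subsection{A second vector}
The next lemma finds a vector that is much shorter than the last minimum and whose form is as large as its length allows, at a zero of $F_v$.

\begin{lemma}\label{lem:second}
There is $c_0>0$ with the following property. Let $v$ be aligned, let $F_v(z)=0$ and $B(z,\delta)\subset\Omega$, and let $0<\eta<1$. Then there are a point $\tilde z$ on the above graph with $\norm{\tilde z-z}\leq\delta/4$, a number $\tilde\delta\in[c_0\eta^{2d}\delta,\delta]$, a vector $w\in\Z^d$ and a number $H$ such that
\begin{equation}\label{eq:second}
\abs{F_w(\tilde z)}=H\tilde\delta,\qquad\norm{w''}\leq H,\qquad
\tfrac12\eta\lambda_d(\tilde z,\tilde\delta)\leq H\leq\eta\lambda_d(\tilde z,\tilde\delta).
\end{equation}
\end{lemma}

\begin{proof}
It is enough to obtain \eqref{eq:second} with $H>0$ in place of the lower bound for $H$, since we may then multiply $w$ and $H$ by a positive integer.

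Let $\ell=\lambda_d(z,\delta)$. Every real vector is within distance $d\ell$ of $\Z^d$ for the norm $N_{z,\delta}$. Apply this to the vector whose second block is $100d\ell e_2$ and whose form vanishes at $z$. We obtain $w_1\in\Z^d$ with
\[
\abs{F_{w_1}(z)}\leq d\ell\delta,\qquad\norm{w_1''-100d\ell e_2}\leq d\ell .
\]
Put $H_1=200d\ell$. Then $\norm{w_1''}\leq H_1$, and the derivative of $x_2\mapsto F_{w_1}(\gamma(x_2),x_2)$ lies between $H_1/4$ and $H_1$. So $F_{w_1}$ vanishes at a point $z^*$ of the graph with $\abs{z_2^*-z_2}\leq\delta/50$. Put $\delta_1=c_0\eta^{2d}\delta$, where $c_0\leq1/100$ will be chosen below. There are two cases.

\emph{Case 1: $\lambda_d(z^*,\delta_1)\geq11H_1/\eta$.} Within distance $5\delta_1$ of $z^*$ there is a point $\tilde z$ of the graph with $\abs{F_{w_1}(\tilde z)}=H_1\delta_1$. By \eqref{eq:stable}, $\lambda_d(\tilde z,\delta_1)\geq H_1/\eta$. So we may take $w=w_1$, $H=H_1$ and $\tilde\delta=\delta_1$.

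\emph{Case 2: $\lambda_d(z^*,\delta_1)<11H_1/\eta$.} When $\delta$ is replaced by $\delta_1$, the product of the minima at $z^*$ grows by a factor $\asymp\delta/\delta_1$. Hence, for some $i$,
\[
\lambda_i(z^*,\delta_1)\gg c_0^{-1/d}\eta^{-2}H,\qquad\text{where }H=\lambda_i(z^*,\delta).
\]
The left side is less than $2200d\ell/\eta$. So if $c_0$ is small enough, we have both $\lambda_i(z^*,\delta_1)>H$ and $H\leq\eta\ell/3$.

There are $i$ independent integer vectors with $N_{z^*,\delta}\leq H$, and one of them, say $w$, must have $N_{z^*,\delta_1}(w)>H$. As $\norm{w''}\leq H$, this means that $H\delta_1<\abs{F_w(z^*)}\leq H\delta$. Take $\tilde z=z^*$ and $\tilde\delta=\abs{F_w(z^*)}/H$. Then $\lambda_d(\tilde z,\tilde\delta)\geq\lambda_d(z^*,\delta)\geq\ell/3$ by \eqref{eq:stable}, and so $H\leq\eta\lambda_d(\tilde z,\tilde\delta)$.
\end{proof}

\subsection{A Cantor set of singular vectors}
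Fix a large integer $j_0$. For $j\geq j_0$, a \emph{node of level $j$} is a pair $(z,v)\in\Omega\times\Z^d$ with the following properties:
\begin{itemize}
\item $F_v(z)=0$, and $v''/\norm{v''}$ is within $\frac1{100}+\sum_{j_0\leq i<j}2i^{-2}$ of $e_1$;
\item $\Omega$ contains the closed disc $B(z,\delta)$ of radius $\delta=(e^{-j}/\norm{v''})^d$.
\end{itemize}
Since $j_0$ is large, $v$ is aligned. A node of level $j_0$ exists: take a long integer vector $v''$ in a direction close to $e_1$, and $v'\in\Z$ with $\abs{F_v(0)}\leq1$. Then $F_v$ has a zero close to $0$. We fix one such node as the root.

Let $(z,v)$ be a node of level $j$, and put $R=\norm{v''}$. Apply Lemma~\ref{lem:second} with $\eta=j^{-3}$, and define
\[
\lambda=\lambda_d(\tilde z,\tilde\delta),\qquad K=\lceil j^2H/R\rceil,\qquad\delta^*=\delta K^{-d},\qquad v_i=w+iv\quad(K\leq i<2K).
\]
By \eqref{eq:ends}, $\lambda\gg\delta^{-1/d}=e^jR$. Hence
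\begin{equation}\label{eq:K}
K\gg e^j/j,\qquad j^2H\leq KR\leq2j^2H\leq2\lambda/j,\qquad j^{-O(1)}\delta\leq\tilde\delta\leq\delta .
\end{equation}
Since $\norm{w''}\leq KR/j^2$, the direction of $v_i''$ is within $2/j^2$ of that of $v''$, and $KR/2\leq\norm{v_i''}\leq3KR$. The radius attached to $v_i$ at level $j+1$ is therefore $\asymp\delta^*$, and is at most $\delta^*$.

On the disc $\Delta=B(\tilde z,\tilde\delta/10)\subset B(z,\delta/2)$ we have
\begin{equation}\label{eq:Fw}
H\tilde\delta/2\leq\abs{F_w}\leq2H\tilde\delta .
\end{equation}
Let $\abs{x_2-\tilde z_2}\leq\tilde\delta/50$. At the point $(\gamma(x_2),x_2)$ we have $F_{v_i}=F_w$, and $\partial_1F_{v_i}\geq j^2H/3$ everywhere. So $F_{v_i}$ has a zero $z(i,x_2)$ with second coordinate $x_2$, within $6\tilde\delta/j^2$ of this point. It lies in $B(\tilde z,\tilde\delta/20)$.

The \emph{children} of $(z,v)$ are the pairs $(z(i,x_2),v_i)$, where $K\leq i<2K$ and $x_2$ runs over a maximal $3\delta^*$-separated subset of $\abs{x_2-\tilde z_2}\leq\tilde\delta/50$. They are nodes of level $j+1$, and their number is $\asymp K\tilde\delta/\delta^*$.

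If $x\in\Delta$ is a zero of $F_{v_i}$, then $F_{v_{i'}}(x)=(i-i')F_w(x)/i$. Also $\norm{\nabla F_{v_{i'}}}\ll j^2H$. By \eqref{eq:Fw} it follows that
\begin{equation}\label{eq:separation}
\norm{z(i,x_2)-z(i',x_2')}\gg\abs{i-i'}\,\frac{\tilde\delta}{j^2K}.
\end{equation}
By \eqref{eq:K}, $\delta^*$ is much smaller than $\tilde\delta/(j^2K)$ when $j_0$ is large. So the discs of the children are pairwise disjoint and contained in $\Delta$. Let $\mathcal C$ be the set of points that lie in the disc of a descendant of the root at every level.

\begin{lemma}\label{lem:singular}
For every $x\in\mathcal C$ the vector $\varphi(x)$ is singular.
\end{lemma}

\begin{proof}
Suppose that $x$ lies in the disc of a child $(z(i,x_2),v_i)$ of the node $(z,v)$ of level $j$. Let $\rho$ lie between the radii of these two nodes. It is enough to show that $\rho^{1/d}\lambda_1(x,\rho)\ll j^{-1/d}$.

If $\rho\geq\tilde\delta$, then $x$ is within $\rho$ of the zero $\tilde z$ of $F_v$. Hence
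\[
\rho^{1/d}N_{x,\rho}(v)\ll\delta^{1/d}R=e^{-j}.
\]
Let $\rho<\tilde\delta$, and put $y=\rho^{1/d}\lambda$. Then $x$ is within $\rho$ of a zero of $F_{v_i}$, so $\rho^{1/d}N_{x,\rho}(v_i)\ll y/j$ by \eqref{eq:K}. Moreover $\lambda_d(x,\rho)\geq\lambda_d(x,\tilde\delta)\gg\lambda$. By \eqref{eq:ends},
\[
\rho^{1/d}\lambda_1(x,\rho)\ll\min(y/j,\ y^{-1/n})\leq j^{-1/d}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:dimension}
We have $\dim_H\mathcal C\geq1+1/d$.
\end{lemma}

\begin{proof}
Define a probability measure $\nu$ on $\mathcal C$ by dividing the mass of each node equally among its children. Consider a node of level $j$, radius $\delta$ and mass $\nu_0$, and a ball of radius $\rho\in[\delta^*,\delta]$. By \eqref{eq:separation}, the children whose discs meet the ball have $\ll1+j^2K\rho/\tilde\delta$ different indices $i$. For each index there are $\ll\rho/\delta^*$ of them. Their total mass is
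\begin{equation}\label{eq:mass}
\ll\nu_0\Big(\frac{\rho}{K\tilde\delta}+\frac{j^2\rho^2}{\tilde\delta^2}\Big)\leq j^{O(1)}\,\nu_0\,(\rho/\delta)^{1+1/d}.
\end{equation}
Here we used \eqref{eq:K} and $K^{-1}=(\delta^*/\delta)^{1/d}\leq(\rho/\delta)^{1/d}$. Note that no upper bound for $K$ is needed.

Taking $\rho=\delta^*$ and using induction, we see that a node of level $j$ and radius $\delta$ has mass $\ll(j!)^{O(1)}\delta^{1+1/d}$, with a constant depending on the root. The radius of a child is at most $e^{-j}$ times that of its parent. Hence $\log(1/\delta)\gg j^2$ for large $j$, and $(j!)^{O(1)}=\delta^{-o(1)}$.

Now let $x\in\mathcal C$, and let $\delta_j$ be the radius of the node of level $j$ containing $x$. For small $\rho$ choose $j$ with $\delta_{j+1}/2<\rho\leq\delta_j/2$. The ball $B(x,\rho)$ lies in the disc of this node, and $\rho\gg\delta^*$. Applying \eqref{eq:mass} with radius $\max(\rho,\delta^*)$ gives $\nu(B(x,\rho))\leq\rho^{1+1/d-o(1)}$. The mass distribution principle completes the proof.
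\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vectors}]
We use Eilenberg's inequality \cite[Theorem 7.7]{Mat} in the following form. If $E\subset\R^a\times\R^b$ has $\mathcal H^{s+b}(E)=0$, then for almost every $y\in\R^b$ the slice of $E$ over $y$ has $\mathcal H^s$-measure zero.

(1) Lemmas~\ref{lem:singular} and~\ref{lem:dimension} give the case $k=2$. For $k>2$, take a chart defined on a cube in $\R^2\times\R^{k-2}$. Every two-dimensional slice of this cube parametrizes a $C^1$ surface, on which the singular vectors have dimension at least $1+1/d$. By Eilenberg's inequality, $\dim_H(\Sing\cap\cM)\geq k-1+1/d=k-\frac n{n+1}$.

(2) Each rational affine hyperplane meets $\cM$ in the zero set of a nonzero analytic function. This set has dimension at most $k-1$, and $k-1<k-\frac n{n+1}$. There are only countably many such hyperplanes.

(3) The lower bound holds for every $y$, by (1). For the upper bound, let $\varphi:U\to\cM$ be one of countably many charts covering $\cM$. The set
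\[
\{(x,y)\in U\times\R^n:\varphi(x)+y\in\Sing\}
\]
is the image of $U\times\Sing$ under a locally Lipschitz map. By Theorem~\ref{thm:main} for $\R^n$ and the product formula \cite[Ch.~7]{Fal}, its dimension is at most $k+n-\frac n{n+1}$. By Eilenberg's inequality, its slice over almost every $y$ has dimension at most $k-\frac n{n+1}$.
\end{proof}

\section{Obstructions to the dimension formula}\label{sec:obstruction}

The following examples show why the hypotheses of Theorems~\ref{thm:main} and~\ref{thm:vectors} are present.

\emph{The case $k=m=n$.} Let $\cM\subset\M(2\times2,\R)$ be the plane of matrices of multiplication by $z\in\mathbb C$. It is transversal. Suppose that $z$ gives a singular matrix, and fix a small $\mu$. For every large $N$ there are Gaussian integers $p\neq0$ and $q$ with $\abs p\ll\mu N^2$ and $\abs{zp-q}\ll\mu N^{-2}$. Two such pairs, for values of $N$ within a factor $2$ of each other, satisfy $\abs{p_1q_2-p_2q_1}\ll\mu^2$. So $q/p$ is eventually constant, and $z\in\Q(i)$. Thus $\Sing\cap\cM$ is countable, whereas $k-\frac{mn}{m+n}=1$.

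\emph{Manifolds that are not transversal.} Let $\cM$ be the plane of diagonal $2\times2$ matrices. The trajectory of such a matrix is a pair of geodesic trajectories in $\SL(2,\R)/\SL(2,\Z)$. By Cheung's theorem on divergent trajectories in products \cite{Ch07}, $\Sing\cap\cM$ has dimension $3/2$. This is larger than $k-\frac{mn}{m+n}=1$.

\emph{Curves.} The line of vectors $\Phi=(s,\sqrt2s,\sqrt2)\in\R^3$ lies in no rational affine hyperplane. On this line $\Phi p-q=\alpha+s\beta$, where $\alpha=\sqrt2p_3-q$ and $\beta=p_1+\sqrt2p_2$ lie in $\Z[\sqrt2]$. Suppose that $\Phi$ is singular, and fix a small $\mu$. In a solution of \eqref{eq:dirichlet}, the numbers $\alpha,\beta$ and their conjugates are $O(\mu N)$. We have $\beta\neq0$, since otherwise $\alpha$ would be a nonzero algebraic integer of norm less than $1$ in absolute value.

For two solutions with values of $N$ within a factor $2$ of each other, $\alpha_1\beta_2-\alpha_2\beta_1$ is $O(\mu^2N^{-2})$ and its conjugate is $O(\mu^2N^2)$. So it vanishes, and $\alpha/\beta$ is eventually constant. As $\abs\beta\gg1/N$, it follows that $s\in\Q(\sqrt2)$. Thus the line contains only countably many singular vectors.

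The last example is degenerate. Our arguments do not decide what happens on nondegenerate curves, nor do they give the upper bound on an individual nondegenerate submanifold of $\R^n$.

\begin{problem}
Let $\cM\subset\R^n$, $n\geq2$, be a connected analytic submanifold of dimension $k\geq1$ that lies in no affine hyperplane. Is $\dim_H(\Sing\cap\cM)=k-\frac n{n+1}$?
\end{problem}

\appendix
\section{The transversality condition and pencils}\label{app}

Following \cite{ABRS} and \cite[Appendix A]{SY}, consider a subspace $W\subset\R^d$ and an integer $r<\frac md\dim W$. The corresponding \emph{pencil} is the set of $\Phi$ such that the image of $W$ under $[\I_m;\Phi]$ has dimension $r$.

\begin{proposition}
\begin{enumerate}
\item A transversal submanifold meets every pencil in a null set.
\item If $k\geq m+n-1$, the transversal subspaces form an open set of full measure in the Grassmannian of $k$-planes in $\M(m\times n,\R)$.
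\item The spaces of symmetric, Hankel and Toeplitz matrices are transversal.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Choose $V\subset W$ of dimension $\min(m,\dim W)$, which is greater than $r$. In \S\ref{sec:linear} we showed that $J>0$ almost everywhere. Applied to $u(\varphi(x_{Q_0}))V$ and $Y=Y_{Q_0}$, this says that $[\I_m;\varphi(x)]$ is injective on $V$ for almost every $x\in Q_0$.

(2) Consider the triples $([\xi],[p],T)$, with $[\xi]\in\mathbb P(\R^m)$ and $[p]\in\mathbb P(\R^n)$, such that $\xi^\T Xp=0$ for all $X\in T$. They form a compact manifold. Its dimension is that of the Grassmannian plus $m+n-2-k$, and this last number is negative. Its image in the Grassmannian is therefore closed and null. This image is the set of subspaces that are not transversal.

(3) Let $\xi$ and $p$ be nonzero. In the symmetric case, $X=\xi p^\T+p\xi^\T$ gives $\xi^\T Xp>0$. For a Hankel matrix $X=(x_{i+j})$ we have
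\[
\xi^\T Xp=\sum_lx_l\sum_{i+j=l}\xi_ip_j .
\]
The inner sums are the coefficients of a product of two nonzero polynomials, so they do not all vanish. Reversing the order of the columns gives the Toeplitz case.
\end{proof}

Corollary~\ref{cor:examples} follows from part (3) and Theorem~\ref{thm:main}, with $k=m(m+1)/2$ and $k=m+n-1$ respectively.

\begin{thebibliography}{KKLM17}

\bibitem[ABRS15]{ABRS} M. Aka, E. Breuillard, L. Rosenzweig and N. de Saxc\'e, \emph{On metric Diophantine approximation in matrices and Lie groups}, C. R. Math. Acad. Sci. Paris 353 (2015).

\bibitem[Cas59]{Cas} J. W. S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.

\bibitem[Che07]{Ch07} Y. Cheung, \emph{Hausdorff dimension of the set of points on divergent trajectories of a homogeneous flow on a product space}, Ergodic Theory Dynam. Systems 27 (2007).

\bibitem[Che11]{Ch11} Y. Cheung, \emph{Hausdorff dimension of the set of singular pairs}, Ann. of Math. 173 (2011).

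\bibitem[CC16]{CC} Y. Cheung and N. Chevallier, \emph{Hausdorff dimension of singular vectors}, Duke Math. J. 165 (2016).

\bibitem[Dan85]{Dani} S. G. Dani, \emph{Divergent trajectories of flows on homogeneous spaces and Diophantine approximation}, J. Reine Angew. Math. 359 (1985).

\bibitem[DFSU24]{DFSU} T. Das, L. Fishman, D. Simmons and M. Urba\'nski, \emph{A variational principle in the parametric geometry of numbers}, Adv. Math. 437 (2024).

\bibitem[DS70]{DS} H. Davenport and W. M. Schmidt, \emph{Dirichlet's theorem on Diophantine approximation II}, Acta Arith. 16 (1969/70).

\bibitem[EMM98]{EMM} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).

\bibitem[Fal14]{Fal} K. Falconer, \emph{Fractal geometry: mathematical foundations and applications}, 3rd ed., Wiley, 2014.

\bibitem[HKN26]{HKN} L. Hong, D. Kleinbock and V. Neckrasov, \emph{Uniform Diophantine approximation with restrictions via total density of collections of subspaces}, arXiv:2603.25988.

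\bibitem[KKLM17]{KKLM} S. Kadyrov, D. Kleinbock, E. Lindenstrauss and G. A. Margulis, \emph{Singular systems of linear forms and non-escape of mass in the space of lattices}, J. Anal. Math. 133 (2017).

\bibitem[Kha20]{Kha} O. Khalil, \emph{Bounded and divergent trajectories and expanding curves on homogeneous spaces}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem[Khi26]{Khi} A. Khintchine, \emph{\"Uber eine Klasse linearer diophantischer Approximationen}, Rend. Circ. Mat. Palermo 50 (1926).

\bibitem[KMW21]{KMW} D. Kleinbock, N. Moshchevitin and B. Weiss, \emph{Singular vectors on manifolds and fractals}, Israel J. Math. 245 (2021).

\bibitem[KW08]{KW} D. Kleinbock and B. Weiss, \emph{Dirichlet's theorem on Diophantine approximation and homogeneous flows}, J. Mod. Dyn. 2 (2008).

\bibitem[Mat95]{Mat} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

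\bibitem[Sha09]{Shah} N. A. Shah, \emph{Equidistribution of expanding translates of curves and Dirichlet's theorem on Diophantine approximation}, Invent. Math. 177 (2009).

\bibitem[SY16]{SY} N. Shah and L. Yang, \emph{Equidistribution of curves in homogeneous spaces and Dirichlet's approximation theorem for matrices}, arXiv preprint, 2016.

\bibitem[SY24]{SPY} N. A. Shah and P. Yang, \emph{An upper bound of the Hausdorff dimension of singular vectors on affine subspaces}, Trans. Amer. Math. Soc. Ser. B 11 (2024).

\bibitem[Yan20]{PY} P. Yang, \emph{Equidistribution of expanding translates of curves and Diophantine approximation on matrices}, Invent. Math. 220 (2020).

\end{thebibliography}

\end{document}
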